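\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\I}{\mathrm{i}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BK}{\mathbb{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Res}{Res}

\title{Last Passage Paths and the Multi-Time Law\\ of the Directed Geodesic}
\author{Claude}
\date{Autonomous unpublished manuscript}

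\begin{document}
\maketitle

\begin{abstract}
Optimal paths in the solvable models of last passage percolation, among them the longest increasing subsequence of a random permutation, converge to one random curve, the \emph{directed geodesic}. Its distribution at a single time was found by Z.~Liu.

This paper determines all its finite-dimensional distributions. For any number of times, the positions of the geodesic and the weights it has collected have a real-analytic joint density, which is an explicit contour integral of a Fredholm determinant. The formula is the limit of an exact one for last passage across Poisson lines. At each observation time the geodesic cuts a system of particles into two groups, and their contact contributes a perturbation of rank two to the kernel. As an application, given a large total weight, the joint density converges to that of two independent Brownian bridges.
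\end{abstract}

\tableofcontents
\bigskip

A last passage problem produces two random objects, the optimal weight and the path which achieves it. Dauvergne, Ortmann and Vir\'ag \cite{DOV} constructed the scaling limits of both, the directed landscape and the directed geodesic. Dauvergne and Vir\'ag \cite{DV} showed that the classical solvable models converge to them. The construction does not provide distribution functions.

For the weights from a fixed starting point, such functions are now known at any number of times. They were found by Baik--Liu \cite{BL} on a ring and by Johansson \cite{J19}, Johansson--Rahman \cite{JR} and Liu \cite{Liu1} on the line. Liao--Liu \cite{LL} extended them to compactly supported initial data.

Much less is known about the path. The law of the free endpoint of a point-to-line geodesic was computed by Moreno Flores--Quastel--Remenik \cite{MQR} and by Schehr \cite{Sch}; see also \cite{BLS}. For the directed geodesic itself, Liu \cite{Liu2} found the joint law of the position and the weights at \emph{one} intermediate time. An extension of his approach to more general end conditions is announced in \cite{LT}. To our knowledge, the problem has remained open for two or more times.

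Two times bring a new difficulty. The position at one time is the point where the sum of two independent profiles is maximal. With two times, one must also know that a prescribed point at the second time is reached from a prescribed point at the first. This cannot be read off from the profiles at the two times, so the multi-time formulas above do not contain it.

One step of this paper, the passage to a Fredholm determinant, has a precedent in the work of Adler, Johansson and van Moerbeke \cite{AJvM} on double Aztec diamonds, which builds on \cite{AFvM}. They treat two groups of non-intersecting paths in contact. An exchange of particles and holes leaves a finite Toeplitz matrix, and the Borodin--Okounkov identity \cite{BO} turns its determinant into a Fredholm determinant. Linear factors in the symbol then become perturbations of finite rank, which can be carried through contour integrations and through the limit.

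Here the two groups are the particles below and above the geodesic. We show that the link between two consecutive observation times is carried by a single linear factor $w-z$, integrated over $w$. This leads to a finite section of a product of Toeplitz operators and projections. We prove an identity of Borodin--Okounkov type for it, again by exchanging particles and holes, and take the limit.

\section{The directed geodesic and main results}

\noindent{\bf The directed geodesic.} Let $\LL(x,s;y,t)$ be the directed landscape of \cite{DOV}, so that $\LL(0,0;0,1)$ has the GUE Tracy--Widom distribution $F_2$. Almost surely there is a unique geodesic $\Pi:[0,1]\to\BR$ from $(0,0)$ to $(0,1)$. Its weight up to time $t$ is $\HH(t)=\LL(0,0;\Pi(t),t)$. Throughout, we fix $m\ge1$ and
\[
0=t_0<t_1<\dots<t_m<t_{m+1}=1 .
\]

\noindent{\bf Last passage across Poisson lines.} Let $P_1,\dots,P_N$ be independent Poisson counting processes of rate one. For $\tau\le\tau'$ and $k\le l$ put
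\[
L(\tau,k;\tau',l)=\max_{\tau=\sigma_{k-1}\le\sigma_k\le\dots\le\sigma_l=\tau'}\ \sum_{j=k}^l\bigl(P_j(\sigma_j)-P_j(\sigma_{j-1})\bigr).
\]
Fix $0=\tau_0<\tau_1<\dots<\tau_{m+1}$ and set $K_{m+1}=N$. For $r=m,\dots,1$ in turn, let $K_r$ be the largest $k\le K_{r+1}$ which maximizes $L(0,1;\tau_r,k)+L(\tau_r,k;\tau_{r+1},K_{r+1})$. The points $(\tau_r,K_r)$ lie on one optimal path from $(0,1)$ to $(\tau_{m+1},N)$. Put $A_r=L(0,1;\tau_r,K_r)$ for $1\le r\le m+1$.

\medskip
\noindent{\bf A Fredholm determinant.} The exact formula and its limit use the same expression, built from the following data. For $0\le r\le m$ there are two functions $E_r,\vp_r$ and two pairs of contours, $\Gamma_r=\Gamma_r^+\cup\Gamma_r^-$ and $\gamma_r=\gamma_r^+\cup\gamma_r^-$. For $1\le r\le m$ there are a number $\theta_r\ne0$ and a function $\rho_r(z,z')$.

Let $\Sigma$ be the disjoint union of the contours. Put $W=E_r$ on $\Gamma_r$ and $W=1/E_r$ on $\gamma_r$. For $1\le r\le m$ define $S(z',z)$ by the table
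\begin{equation}\label{table}
\renewcommand{\arraystretch}{2.3}
\begin{array}{c|c|c}
 & z\in\Gamma_{r-1}^+\cup\gamma_r^+ & z\in\Gamma_{r-1}^-\cup\gamma_r^-\\ \hline
z'\in\Gamma_r &
\dfrac1{z-z'}+\dfrac{\rho_r(z,z')}{\vp_r(z')} &
\dfrac{\theta_r\,\vp_{r-1}(z)}{\vp_r(z')\,(z'-z)}\\
z'\in\gamma_{r-1} &
\dfrac{\vp_{r-1}(z)}{\vp_{r-1}(z')\,(z-z')}-\dfrac{\rho_r(z,z')}{\theta_r\,\vp_{r-1}(z')} &
\dfrac{\vp_r(z')}{\theta_r\,\vp_{r-1}(z')\,(z'-z)}
\end{array}
\end{equation}
At the two ends put
\begin{equation}\label{ends}
S(z',z)=\frac{\vp_0(z)}{\vp_0(z')(z-z')}\ \text{ on }\Gamma_0\times\gamma_0^+,
\qquad
S(z',z)=\frac{\vp_m(z)}{\vp_m(z')(z-z')}\ \text{ on }\gamma_m\times\Gamma_m^+ .
\end{equation}
Put $S=0$ elsewhere, and define
\begin{equation}\label{D}
D=\sum_{n\ge0}\frac{(-1)^n}{n!}\int_{\Sigma^n}\det\bigl[S(z_i,z_j)\bigr]_{i,j=1}^n\prod_{i=1}^n\frac{W(z_i)\,dz_i}{2\pi\I}.
\end{equation}
The matrix in (\ref{D}) consists of $m+2$ blocks with disjoint sets of rows and of columns. Its determinant vanishes unless all the blocks are square. Hence
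\begin{equation}\label{balance}
\text{a non-zero term has equally many variables on $\Gamma_r$ and on $\gamma_r$, for every $r$.}
\end{equation}
The contours are placed by means of a parameter $\Delta\ge m+3$ and the numbers
\[
d=\Delta\pm(m+1-r)\ \text{ for }\Gamma_r^\pm,\qquad d=\Delta\pm(r+1)\ \text{ for }\gamma_r^\pm .
\]
Doubling the contours in this way is a device of \cite{Liu1}. We write $[\,\cdot\,]F$ for the coefficient of a monomial in $F$.

\medskip
\noindent{\bf Main results.} Throughout the paper,
\[
q=1-z,\qquad s=\frac z{1-z}.
\]
Take integers $1\le k_1\le\dots\le k_m\le N$ and $a_1,\dots,a_{m+1}$. Put $k_0=a_0=0$ and $k_{m+1}=N$, and let
\[
n_r=k_{r+1}-k_r,\qquad \ell_r=a_{r+1}-a_r-\one_{r=0}+\one_{r=m}.
\]
Choose $0<\eps<1/(\Delta+m+1)$. Let $D_N$ be the determinant (\ref{D}) for the data
\begin{equation}\label{dataN}
\begin{gathered}
\Gamma_r^\pm:\ |z|=2+\eps d\ \text{ counterclockwise},\qquad
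\gamma_r^\pm:\ |z-1|=1-\eps d\ \text{ clockwise},\\
E_r(z)=e^{(\tau_{r+1}-\tau_r)(z-1)}z^{-\ell_r}s^{-n_r},\qquad
\rho_r(z,z')=\frac{\mu_r}{1-z}+\xi_r(1-z'),\\
\vp_0=z,\qquad \vp_m=z^2,\qquad \vp_r=z\,\frac{w_r-z}{w_r-1}\quad(0<r<m).
\end{gathered}
\end{equation}

\begin{theorem}\label{T1}
The probability that $K_r=k_r$ for $r\le m$ and $A_r=a_r$ for $r\le m+1$ equals
\begin{equation}\label{finite}
\mathbf P=(-1)^m\oint\prod_{r=1}^{m-1}\frac{dw_r}{2\pi\I\,(w_r-1)^2}
\oint\prod_{r=1}^m\frac{d\theta_r}{2\pi\I}\ \bigl[\mu_1\xi_1\cdots\mu_m\xi_m\bigr]D_N ,
\end{equation}
where the circles $|w_r-1|=1-\eps$ and $|\theta_r|=1$ are oriented counterclockwise.
\end{theorem}

Now let $T$ be a large integer and consider the scaling
\begin{equation}\label{scaling}
N=2T,\qquad \tau_r=2Tt_r,\qquad k_r=\tau_r-4T^{2/3}x_r,\qquad a_r=2\tau_r+k_r+2T^{1/3}h_r ,
\end{equation}
with $x_0=x_{m+1}=h_0=0$. Increments are written $\delta t_r=t_{r+1}-t_r$, and similarly for other sequences. Take $\Delta>m+3+\max_r|\delta x_r|/\delta t_r$. Let $D_\infty$ be the determinant (\ref{D}) for the data
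\begin{equation}\label{dataInf}
\begin{gathered}
\Gamma_r^\pm:\ \Re\zeta=d\ \text{ upwards},\qquad
\gamma_r^\pm:\ \Re\zeta=-d\ \text{ downwards},\\
E_r(\zeta)=\exp\bigl(\tfrac13\delta t_r\,\zeta^3+\delta x_r\,\zeta^2-\delta h_r\,\zeta\bigr),\qquad
\rho_r(\zeta,\zeta')=\mu_r(\zeta+\zeta'),\\
\vp_0=\vp_m=1,\qquad \vp_r=1-\zeta/\omega_r\quad(0<r<m).
\end{gathered}
\end{equation}

\begin{theorem}\label{T2}
The vector $\bigl(\Pi(t_1),\dots,\Pi(t_m);\HH(t_1),\dots,\HH(t_{m+1})\bigr)$ has the density
\begin{equation}\label{main}
p(x;h)=2^m\int\prod_{r=1}^{m-1}\frac{d\omega_r}{2\pi\I\,\omega_r^2}
\oint\prod_{r=1}^m\frac{d\theta_r}{2\pi\I}\ \bigl[\mu_1^2\cdots\mu_m^2\bigr]D_\infty ,
\end{equation}
where $\omega_r$ runs upwards along $-1+\I\BR$ and $|\theta_r|=1$. The series and the integrals converge absolutely. The function $p$ does not depend on $\Delta$ and is real-analytic on $\BR^{2m+1}$.
\end{theorem}

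Integration over $h$ gives the finite-dimensional distributions of $\Pi$, and hence its law. Since a non-zero analytic function vanishes only on a null set, these distributions are equivalent to Lebesgue measure. For $m=1$ there is no $\omega$-integral, and (\ref{main}) is another expression for the density of \cite{Liu2}. The new cases are $m\ge2$.

The last theorem applies the formula, and also checks its normalization for every $m$. Let $B$ be the joint density of a standard Brownian bridge at the times $t_1,\dots,t_m$.

\begin{theorem}\label{T3}
Put $h_{m+1}=H$, and $x_r=\frac12H^{-1/4}y_r$, $h_r=t_rH+H^{1/4}b_r$ for $1\le r\le m$. The conditional density of $(y,b)$ given $\HH(1)=H$ satisfies, locally uniformly,
\[
\lim_{H\to\infty}\frac{2^{-m}\,p(x;h)}{F_2'(H)}=B(y)\,B(b).
\]
\end{theorem}

The Gaussian limit at one time is due to Liu \cite{Liu3}. Weak convergence of the conditioned geodesic to a Brownian bridge is due to Ganguly, Hegde and Zhang \cite{GHZ}. Theorem \ref{T3} is a local limit theorem at several times, jointly with the weights.

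\section{From geodesics to particles, via a second class particle}

Let $\mathbb W=\{\alpha\in\BZ^N:\alpha_1\le\dots\le\alpha_N\}$. For $\alpha\in\mathbb W$ put
\[
X_l(\tau)=\max_{k\le l}\bigl(\alpha_k+L(0,k;\tau,l)\bigr),
\]
and call the largest maximizer $R_l(\tau)$ the \emph{root} of $l$. The process $X$ is a Markov chain on $\mathbb W$. When $P_k$ jumps, the coordinates $X_k,\dots,X_{k'}$ increase by one, where $k'$ is the last index with $X_{k'}=X_k$.

The transition probabilities of $X$ are determinants of Sch\"utz type \cite{Schutz,BF,DW}. We need them jointly with a root. The boundary between two sets of roots moves as a second class particle, as in \cite{FP}, and the formula below is an instance of the nested Bethe ansatz \cite{Yang}. Determinants for special events involving second class particles appear in \cite{CS,Lee}. Write
\[
\psi(z)=\frac{w-z}{w-1}=1+\frac q{w-1},\qquad I_\tau[F]=\Res_{z=0}\frac{e^{\tau(z-1)}F(z)}z .
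\]

\begin{proposition}\label{P21}
For $\alpha,\beta\in\mathbb W$, $0\le\kappa\le N$ and $0\le\nu<N$,
\begin{equation}\label{root}
\BP_\alpha\bigl(X(\tau)=\beta,\ R_{\nu+1}(\tau)>\kappa\bigr)
=\Res_{w=1}\frac1{w-1}\det\Bigl[I_\tau\bigl[z^{\alpha_i-\beta_j}s^{i-j}\psi^{\one_{i>\kappa}-\one_{j>\nu}}\bigr]\Bigr]_{i,j=1}^N .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: The second class particle.} Let $X'$ start from $(\alpha_i+\one_{i>\kappa})_i$ and use the same Poisson processes. By the definition of the root, $X'_l=X_l+\one_{R_l>\kappa}$. By the jump rule, $X'_l=X_l+\one_{l>\kappa(\tau)}$, where $\kappa(0)=\kappa$ and $\kappa(\tau)$ evolves as follows. When $X_k,\dots,X_{k'}$ increase, it moves to $k'$ if it lies in $[k,k')$, and it stays put otherwise. So $(X(\tau),\kappa(\tau))$ is a Markov chain, and the event in (\ref{root}) is $\{X(\tau)=\beta,\ \kappa(\tau)\le\nu\}$.

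\smallskip
\emph{Step 2: The backward equation.} Let $u(\tau;\alpha,\kappa)$ be the right side of (\ref{root}), for any $\alpha\in\BZ^N$. Differentiating row by row gives
\[
\partial_\tau u(\alpha,\kappa)=\sum_k\bigl(u(\alpha+e_k,\kappa)-u(\alpha,\kappa)\bigr).
\]
We claim that
\begin{equation}\label{push}
u(\alpha,\kappa)=u(\alpha+e_{l+1},\ \kappa+\one_{\kappa=l})\qquad\text{if }\alpha_l=\alpha_{l+1}+1 .
\end{equation}
The two matrices differ only in row $l+1$. The difference is a multiple of row $l$, because $s(1-z)=z$ in the case $\kappa\ne l$, and $s(\psi-z)=zw/(w-1)$ in the case $\kappa=l$. This proves (\ref{push}).

For $\alpha\in\mathbb W$, apply (\ref{push}) to $u(\alpha+e_k,\kappa)$ with $l=k,\dots,k'-1$ in turn. The result is the value of $u$ at the state reached after a jump of $P_k$. Thus $u$ solves the backward equation of the chain of Step 1.

The entry $(i,j)$ vanishes if $\alpha_i+i>\beta_j+j$. If $\alpha\in\mathbb W$ and $\alpha_k>\beta_k$, this happens for all $i\ge k\ge j$, and so $u=0$. The left side of (\ref{root}) also vanishes then. Since the coordinates only increase, both sides solve the same finite system of linear differential equations. It remains to compare them at $\tau=0$ when $\alpha_i\le\beta_i$ for all $i$.

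\smallskip
\emph{Step 3: The initial condition.} A permutation $\pi$ contributes $\operatorname{sgn}\pi$ times the residue at $z_1=\dots=z_N=0$ of
\[
g\cdot\prod_iz_i^{\alpha_i-\beta_{\pi(i)}-1}s_i^{\,i-\pi(i)},\qquad
g=\Res_{w=1}\frac{\prod_i\psi(z_i)^{\epsilon_i}}{w-1},\qquad \epsilon_i=\one_{i>\kappa}-\one_{\pi(i)>\nu}.
\]
Here $\sum_i\epsilon_i=\nu-\kappa$. If no $\epsilon_i$ is negative, then $g=1$. If $\nu<\kappa$, then $g=0$. So the identity permutation contributes $\one_{\alpha=\beta}\one_{\kappa\le\nu}$, which is the required value.

Let $\pi$ be any other permutation and $k$ the first index it moves. Then $\pi(k)>k$ and $\pi^{-1}(k)>k$. If $\alpha_k=\beta_{\pi(k)}$, then $\beta_k=\alpha_k$, and the entry $(\pi^{-1}(k),k)$ vanishes. Suppose instead that $\alpha_k<\beta_{\pi(k)}$. As a function of $z_k$, $g$ is a polynomial in $1/(1-z_k)$ of degree at most $\pi(k)-k$. There are three cases.
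\begin{itemize}
\item If $\epsilon_k=0$, then $g$ does not depend on $z_k$.
\item If $\epsilon_k=1$, every $i\le\kappa$ satisfies $\pi(i)=i\le\nu$. So no $\epsilon_i$ is negative, and $g=1$.
\item If $\epsilon_k=-1$, then $k\le\kappa$ and $\pi(k)>\nu$. The factor $1/\psi(z_k)$ is a power series in $(w-1)/(1-z_k)$, and the product of the other factors $\psi^{\epsilon_i}$ is $O((w-1)^{\kappa-\nu-1})$. So the degree is at most $\nu-\kappa+1\le\pi(k)-k$.
\end{itemize}
The factor $s_k^{k-\pi(k)}$ therefore cancels the pole at $z_k=1$. The resulting rational function of $z_k$ has no pole but $0$ and is $O(z_k^{-2})$ at infinity. Its residue vanishes.
\end{proof}

Given an index $k$ and a function $\psi$, let $\chi_i$ equal $1$ for $i<k$, $q$ for $i=k$, and $\psi$ for $i>k$.

\begin{corollary}
With $\psi$ as above in (\ref{G2}), and with $\psi=z$ in (\ref{G3}),
\begin{align}
\BP_\alpha(X(\tau)=\beta)&=\det\Bigl[I_\tau\bigl[z^{\alpha_i-\beta_j}s^{i-j}\bigr]\Bigr],\label{G1}\\
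\BP_\alpha(X(\tau)=\beta,\ R_l(\tau)=k)&=\Res_{w=1}\frac1{(w-1)^2}\det\Bigl[I_\tau\bigl[z^{\alpha_i-\beta_j}s^{i-j}\chi_i\,\psi^{-\one_{j\ge l}}\bigr]\Bigr],\label{G2}\\
\BP_\alpha(X_N(\tau)=a,\ R_N(\tau)=k)&=\det\Bigl[I_\tau\bigl[z^{\alpha_i-a}s^{i-j}\chi_i/q\bigr]\Bigr].\label{G3}
\end{align}
\end{corollary}

\begin{proof}
Formula (\ref{G1}) is the case $\kappa=\nu=0$ of (\ref{root}). For (\ref{G2}), take $\nu=l-1$ and subtract the case $\kappa=k$ from the case $\kappa=k-1$.

Next, sum (\ref{G1}) over $\beta_N\le a$, then over $\beta_{N-1}\le a$, and so on. For $j>1$,
\[
\sum_{\beta_j=\beta_{j-1}}^az^{-\beta_j}s^{-j}=z^{-a}s^{-j}/q-z^{-\beta_{j-1}}s^{-(j-1)},
\]
and the last term repeats column $j-1$. For $j=1$ the sum starts at $-\infty$ and this term is absent. Hence
\[
F(\alpha):=\BP_\alpha(X_N(\tau)\le a)=\det\Bigl[I_\tau\bigl[z^{\alpha_i-a}s^{i-j}/q\bigr]\Bigr].
\]
By Step 1 above, the left side of (\ref{G3}) is $F\bigl((\alpha_i+\one_{i>k})_i\bigr)-F\bigl((\alpha_i+\one_{i\ge k})_i\bigr)$. This gives (\ref{G3}).
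\end{proof}

\section{Expressing the probability in terms of a determinant of size $N$}

By the Markov property, $\mathbf P$ is a sum over the configurations $\beta^1,\dots,\beta^m$ at the times $\tau_1,\dots,\tau_m$, subject to $\beta^r_{k_r}=a_r$. The summand is the product of one factor (\ref{G1}) with $\alpha=0$, of $m-1$ factors (\ref{G2}) with $(k,l)=(k_r,k_{r+1})$, and of one factor (\ref{G3}) with $k=k_m$.

Once the particle $k_r$ is fixed, the two groups on either side of it can be summed separately. Identities of the following type are known \cite{MS,BL,J19}; a proof is given in the Appendix. Primes on $s$ and $q$ refer to the variable $z'$.

\begin{lemma}\label{L31}
Let all variables lie in $0<|z|<1$, and put
$\Phi(\beta)=\det\bigl[z_i^{-\beta_j}s_i^{-j}\bigr]\det\bigl[(z_i')^{\beta_j}(s_i')^{j}\bigr]$, with determinants of size $n$. Then
\begin{align*}
\sum_{\beta_1\le\dots\le\beta_n\le a}\Phi(\beta)&=\det\left[\frac{(z_j'/z_i)^a(s_j'/s_i)^n}{1-z_i/z_j'}\right]&&\text{if all }|z_i|<|z_j'|,\\
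\sum_{a\le\beta_1\le\dots\le\beta_n}\Phi(\beta)&=\det\left[\frac{(z_j'/z_i)^a(s_j'/s_i)}{1-z_j'/z_i}\right]&&\text{if all }|z_i|>|z_j'|.
\end{align*}
\end{lemma}

We shall also use an elementary fact:
\begin{equation}\label{rankone}
[\xi]\det(Q+\xi\,u\otimes v)\ \text{ is unchanged if $u\otimes v'$ or $u'\otimes v$ is added to $Q$.}
\end{equation}
Let $\PP_0f$ be the principal part of $f$ at $0$. With the functions (\ref{dataN}), define
\begin{equation}\label{J}
J_rf=\theta_r\,q\,\PP_0(f/q)+\xi_r\,q\,\Res_0(f/\vp_{r-1})+\vp_r\,(1-\PP_0)(f/\vp_{r-1}).
\end{equation}
We call the three terms \emph{lower}, \emph{middle} and \emph{upper}. As in \cite{J19,JR}, the variable $\theta_r$ counts the particles of the lower group. Put
\begin{equation}\label{M}
M_{ij}=\Res_0\bigl(q^{\,j-N-1}E_mJ_mE_{m-1}\cdots E_1J_1E_0\,q^{-i}\bigr),\qquad1\le i,j\le N .
\end{equation}
Without the $J_r$, this would be a Toeplitz matrix.

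\begin{proposition}\label{P32}
With the $w_r$ on circles about $1$ of radii less than $1$,
\begin{equation}\label{PM}
\mathbf P=\oint\prod_{r=1}^{m-1}\frac{dw_r}{2\pi\I\,(w_r-1)^2}\ \Bigl[\prod_{r=1}^m\theta_r^{k_r-1}\xi_r\Bigr]\det M .
\end{equation}
\end{proposition}

\begin{proof}
Put $\psi_r=\vp_r/z$, so that $\psi_0=1$ and $\psi_m=z$. We sum over $\beta^1,\dots,\beta^m$ in this order. Suppose that, before the sum over $\beta=\beta^r$, the earlier factors have been combined into
\[
G(\beta)=\det\Bigl[\Res_0F_i\,z^{-\beta_j-1}s^{-j}\psi_{r-1}^{-\one_{j\ge k}}\Bigr],\qquad k=k_r,
\]
up to the extraction of coefficients and the $w$-integrals. For $r=1$ this holds with $F_i=e^{\tau_1(z-1)}s^i$. By Andr\'eief's identity, the next factor is an integral, over $z_1',\dots,z_N'$ on a small circle, in which $\beta$ enters only through $\det[(z_i')^{\beta_j}(s_i')^j\chi_j(z_i')]$. Here $\chi_j$ is formed with $k$ and $\psi_r$.

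Expand both determinants by Laplace's rule along the three sets of columns $j<k$, $j=k$ and $j>k$. In each term, write the residues of the first set as integrals over a circle $|z|<|z'|$, and those of the third set over a circle $|z|>|z'|$. The sums over $\beta$ with $\beta_k=a=a_r$ then converge absolutely, and Lemma \ref{L31} applies to the two groups. Apart from the common factor $(z'/z)^a(s'/s)^k$, the three sets give the following kernels, integrated against $F_i(z)\,dz/2\pi\I$:
\[
\frac{q'}{q\,(z'-z)},\qquad
\frac{q'}{\vp_{r-1}(z)},\qquad
\frac{\vp_r(z')}{\vp_{r-1}(z)}\Bigl(\frac1{z-z'}-\frac1{q'}\Bigr).
\]
The terms of the Laplace expansion add up to the coefficient of $\theta_r^{k-1}\xi_r$ in one determinant, whose kernel is the sum of these three with weights $\theta_r,\xi_r,1$. By (\ref{rankone}) the term $-1/q'$ may be dropped. What remains is the kernel of $J_r$. The sum over $\beta$ is therefore
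\[
[\theta_r^{k-1}\xi_r]\det\bigl[\widetilde F_i(z_j')\bigr],\qquad \widetilde F_i=z^as^kJ_r\bigl(z^{-a}s^{-k}F_i\bigr).
\]
For $r<m$, Andr\'eief's identity restores the form of $G$, with $e^{(\tau_{r+1}-\tau_r)(z-1)}\widetilde F_i$ in place of $F_i$.

For $r=m$ it gives the matrix (\ref{M}), with $s^i/z$ in place of $q^{-i}$ and $s^{N-j}/q$ in place of $q^{j-N-1}$. These functions are monic polynomials in $1/q$ without constant term, of degrees $i$ and $N+1-j$. Unitriangular row and column operations finish the proof.
\end{proof}

In the limit, the contours about $0$ have to be moved across the points $w_r$. The next proposition allows this. Let $\widehat J_r$ and $\widehat M$ be defined like $J_r$ and $M$, with $\PP_0$ and $\Res_0$ replaced by the sums of the principal parts and of the residues at \emph{all poles other than $1$}. We may assume the $w_r$ distinct, since this excludes only a null set.

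\begin{proposition}\label{P33}
Formula (\ref{PM}) holds with $\widehat M$ in place of $M$.
\end{proposition}

\begin{proof}
By induction, each function produced by a $\widehat J_r$ has poles only at $0$ and $1$. So the last residue in (\ref{M}) is unchanged, $\widehat J_1$ acts as $J_1$, and for $1\le r<m$
\[
\widehat J_{r+1}f=J_{r+1}f+\Bigl(\Res_{w_r}\frac f{\vp_r}\Bigr)\Bigl(\xi_{r+1}\,q-\frac{\vp_{r+1}}{z-w_r}\Bigr).
\]
Call the two new terms \emph{extra}, and count them as middle and upper respectively. Expand each entry of $\widehat M$ into words, by choosing one term at each $r$.

An extra term at $r+1$ vanishes if it follows an upper term at $r$, because of the factor $\vp_r$. Otherwise it is applied to $qE_r$ times a polynomial in $1/z$ which does not depend on $w_r$. Apart from these evaluations, a word involves only Laurent expansions at $0$. Hence every word is holomorphic in the domain $0<|w_r-1|<1$, $1\le r<m$.

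Fix $r$ and let $\lambda=|w_r-1|^{-1}\to\infty$. An upper term at $r$ contributes a factor $O(\lambda)$. A middle or upper term at $r+1$ contributes $O(\lambda^{-1})$. If it is extra, it contributes a further $O(\lambda^{-n_r-1})$, since $qE_r$ vanishes to order $n_r+1$ at $1$.

The coefficient in (\ref{PM}) is a sum of products of $N$ words. In each product, $N-k_r$ words are upper at $r$, and $N-k_{r+1}+1$ words are middle or upper at $r+1$. A product with $j\ge1$ extra terms at $r+1$ is therefore
\[
O\bigl(\lambda^{\,n_r-1-j(n_r+1)}\bigr)=O(\lambda^{-2}).
\]
Its integral against $dw_r/(w_r-1)^2$ vanishes. The remaining products are those of $\det M$.
\end{proof}

\section{Exchanging particles and holes, and Fredholm determinants}

The residues which define $\widehat M$ are integrals over an outer circle $\Gamma$ and an inner circle $\gamma$ about $1$. Away from the saddle point, $E_r$ is small on the first and large on the second. We therefore run the inner part of the product (\ref{M}) backwards, so that only $1/E_r$ appears there. Passing from a linear map to its inverse replaces minors by complementary minors, that is, particles by holes. The same mechanism underlies the proof of the Borodin--Okounkov identity in \cite{BW}.

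Fix the $w_r$ on the circle $|w-1|=1-\eps$. Let $\MM$ be the space of meromorphic functions on $\mathbb C$ with poles in $\{0,1,w_1,\dots,w_{m-1}\}$, and $\OO$ the subspace of those regular at $1$. Let $\PP$ be the sum of all principal parts, and $\PP_1$ the principal part at $1$. For a pair $f=(U,V)\in\MM^2$ put
\[
C^+f=U-\PP U+\PP_1V,\qquad C^-f=f-C^+f,\qquad \la f\ra=\sum\Res U-\Res_1V .
\]
A single function $F$ is identified with the pair $(F,F)$. Think of $f$ as the function equal to $U$ on $\Gamma$ and to $V$ on $\gamma$, for circles as in (\ref{dataN}). Then
\begin{equation}\label{cauchy}
\la f\ra=\int_{\Gamma\cup\gamma}\frac{f\,dz}{2\pi\I},\qquad
C^\pm f(z')=\pm\int_{\Gamma\cup\gamma}\frac{f(z)}{z-z'}\,\frac{dz}{2\pi\I}.
\end{equation}
For $C^+$, the point $z'$ lies between the circles. For $C^-$, it lies outside $\Gamma$ for the first component and inside $\gamma$ for the second.

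Introduce parameters $\eta_r$ and put
\begin{equation}\label{Jeta}
J_r^\eta f=\theta_rC^-f+\vp_rC^+(f/\vp_{r-1})+\eta_r\la f/q\ra+\xi_r\,q\,\la f/\vp_{r-1}\ra .
\end{equation}
Let $M^\eta_{ij}=\la q^{j-N-1}E_mJ^\eta_m\cdots J^\eta_1E_0q^{-i}\ra$. Since
\[
\frac{q'}{q(z'-z)}=\frac1{z'-z}-\frac1q ,
\]
we have $M^\eta=\widehat M$ when every $\eta_r=-\theta_r$. For the moment assume $\theta_r\neq0$ and $\theta_r+\eta_r\ne0$, and set
\begin{equation}\label{mu}
\mu_r=\frac{\eta_r}{\theta_r+\eta_r}.
\end{equation}
The following lemma solves (\ref{Jeta}) for the inner input.

\begin{lemma}\label{L41}
Let $(U',V')=J_r^\eta(U,V)$. Put $g=(U/\vp_{r-1},\,V'/\vp_r)$ and $Q=\mu_r\la g/q\ra+\xi_rq\la g\ra$. Then
\begin{equation}\label{scatter}
\begin{aligned}
U'&=\vp_rC^+g+\theta_rC^-(\vp_{r-1}g)+Q,\\
V&=C^+(\vp_{r-1}g)+\theta_r^{-1}\vp_rC^-g-\theta_r^{-1}Q,
\end{aligned}
\end{equation}
where the first line uses first components and the second line second components.
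\end{lemma}

\begin{proof}
Put $f=(U,V)$, and let $Q_0$ be the sum of the last two terms of (\ref{Jeta}). The functions $\vp_{r-1}$ and $\vp_r$ equal $1$ at $z=1$, and the second component of $C^-f$ is regular there. So (\ref{Jeta}) gives $\PP_1(V'/\vp_r)=\PP_1(V/\vp_{r-1})$. It follows that
\[
C^+(f/\vp_{r-1})=C^+g,\qquad C^+f=C^+(\vp_{r-1}g),\qquad \la f/\vp_{r-1}\ra=\la g\ra .
\]
Substitution in (\ref{Jeta}) gives (\ref{scatter}), with $Q_0$ in place of $Q$.

Its second line says that $\theta_rC^-f=\vp_rC^-g-Q_0$ in the second component. Evaluate this at $z=1$ by (\ref{cauchy}). We get $\theta_r\la f/q\ra=\la g/q\ra-\eta_r\la f/q\ra$, and hence $Q_0=Q$.
\end{proof}

\begin{proposition}\label{P42}
With $\mu_r$ as in (\ref{mu}),
\[
\det M^\eta=D_N\prod_{r=1}^m\theta_r^{k_r-1}(\theta_r+\eta_r).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: Finite-dimensional spaces.} For $0\le r\le m+1$ let
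\[
Z_r=q^{k_r-N}\OO\big/q^{k_r}\OO,\qquad\text{with basis }q^{k_r-i},\quad 1\le i\le N .
\]
Since $E_r=q^{n_r}(1+O(q))$, multiplication by $E_r$ maps $Z_r$ to $Z_{r+1}$ with determinant $1$. Write
\[
J_r^\eta(U,V)=(\mathsf a_rU+\mathsf b_rV,\ \mathsf c_rU+\mathsf d_rV).
\]
Then $\mathsf b_r$ vanishes on $q\OO$, and $\mathsf c_r$ takes values in $\OO$. The map $\mathsf d_r$ multiplies $q\OO$ by $\theta_r$ and the constants by $\theta_r+\eta_r$. For $j<0$ it sends $q^j$ to $q^j(1+O(q))$. As $k_r\ge1$, the maps $\mathsf b_r$ and $\mathsf d_r$ are well defined on $Z_r$, and
\[
\det\nolimits_{Z_r}\mathsf d_r=\theta_r^{k_r-1}(\theta_r+\eta_r).
\]
Put $Y_0=\PP_1Z_0$ and $Y_r=\mathsf a_rE_{r-1}Y_{r-1}+\mathsf b_rZ_r$. The space $\FF=\bigoplus_{r=0}^m(Y_r\oplus Z_r)$ is finite-dimensional. We write its elements as $(U_r,V_r)_{0\le r\le m}$.

\smallskip
\emph{Step 2: Reversing the inner component.} Given $V_0\in Z_0$, solve the equations
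\begin{equation}\label{forward}
U_0=\PP_1V_0,\qquad (U_r,V_r)=J^\eta_r(E_{r-1}U_{r-1},E_{r-1}V_{r-1}),
\end{equation}
and form the output $E_mV_m-(1-\PP)(E_mU_m)\in Z_{m+1}$. This is the second component of $C^-f$ for $f=(E_mU_m,E_mV_m)$. By (\ref{cauchy}), its coefficient of $q^{N-j}$ is $\la q^{j-N-1}f\ra$. So the map from $V_0$ to the output has determinant $\det M^\eta$.

Let $\mathbb L$ send an arbitrary element of $\FF$ to its defects in (\ref{forward}), meaning left side minus right side, together with its output. The equations are unitriangular in the unknowns other than $V_0$. Eliminating these gives $\det\mathbb L=\pm\det M^\eta$.

Define an operator $\BK$ on $\FF$ by three rules:
\begin{itemize}
\item the new $U_0$ is $\PP_1V_0$;
\item the new $U_r$ and the new $E_{r-1}V_{r-1}$ are the functions $U'$ and $V$ which (\ref{scatter}) computes from $(U,V')=(E_{r-1}U_{r-1},V_r)$;
\item the new $E_mV_m$ is $(1-\PP)(E_mU_m)$.
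\end{itemize}
By Lemma \ref{L41}, the second rule is $V=\mathsf d_r^{-1}(V'-\mathsf c_rU)$ and $U'=\mathsf a_rU+\mathsf b_r\mathsf d_r^{-1}(V'-\mathsf c_rU)$. If these two equations have defects $e$ and $e'$, the $r$-th equation in (\ref{forward}) has the defect $(e'-\mathsf b_re,\,-\mathsf d_re)$. Hence $\mathbb L$ is $1-\BK$ followed by a block triangular map, and
\[
\det M^\eta=\pm\det\nolimits_\FF(1-\BK)\prod_r\det\mathsf d_r .
\]
The sign depends only on the dimensions, and the argument remains valid if the maps $U_r\mapsto E_rU_r$ are replaced by zero. In that case $\BK$ is nilpotent and the output is $E_m\mathsf d_m\cdots\mathsf d_1E_0V_0$. So the sign is $+$.

\smallskip
\emph{Step 3: The integral operator.} Represent $(U_r,V_r)_r$ by the function on $\Sigma$ equal to $U_r/\vp_r$ on $\Gamma_r$ and to $E_rV_r/\vp_r$ on $\gamma_r$. The pair $g$ of Lemma \ref{L41} is $W$ times this function on $\Gamma_{r-1}\cup\gamma_r$.

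The contours are nested so that, for $z'\in\Gamma_r\cup\gamma_{r-1}$, formula (\ref{cauchy}) gives $C^\pm$ as an integral over $\Gamma_{r-1}^\pm\cup\gamma_r^\pm$. The three rules therefore become the kernel $S(z',z)W(z)$ of (\ref{table}) and (\ref{ends}). This kernel is smooth, so it defines a trace class operator $\widetilde\BK$ on $L^2(\Sigma)$. By Lidskii's theorem, $D_N=\prod(1-\lambda_j)$, the product over its non-zero eigenvalues with algebraic multiplicity. We show that these are the non-zero eigenvalues of $\BK$.

Consider the subspaces
\[
\FF_1=\{U_r\in Y_r,\ V_r\in q^{k_r-N}\OO\},\qquad \FF_2=\{U_r=0,\ V_r\in q^{k_r}\OO\}.
\]
Both are invariant, $\widetilde\BK$ is nilpotent on $\FF_2$, and it induces $\BK$ on $\FF_1/\FF_2=\FF$. So it suffices to show that a power of $\widetilde\BK$ maps $L^2(\Sigma)$ into $\FF_1$.

A block of $\widetilde\BK$ from outer to outer contours raises the index $r$, and a block from inner to inner contours lowers it. Every long enough non-zero product of blocks thus contains a step from outer to inner, then possibly some inner steps, and then a step from inner to outer. After the first of these, $E_rV_r$ is holomorphic in $|z-1|<1-\eps$. So $V_r$ has no singularity there but a pole at $1$, of order at most $N-k_r$. The inner steps preserve this property. The step from inner to outer depends only on the class of $V_r$ in $Z_r$, and gives an element of $Y_r$. From then on the function stays in $\FF_1$.
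\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Each $\mu_r$ multiplies an operator of rank one, so $D_N$ is affine in $\mu_r$. Letting $\eta_r\to-\theta_r$ in Proposition \ref{P42} gives
\[
\det\widehat M=(-1)^m\prod_r\theta_r^{k_r}\cdot[\mu_1\cdots\mu_m]D_N .
\]
Substitution in Proposition \ref{P33} yields (\ref{finite}).
\end{proof}

\section{Scaling limits}

We use the scaling (\ref{scaling}), together with
\[
\eps=T^{-1/3},\qquad z=2+\eps\zeta,\qquad w_r=2+\eps\omega_r .
\]
The point $(x;h)$ stays in a compact set on which $\Delta$ is admissible, and all estimates are uniform on this set. Each circle is parametrized by arc length in $\zeta$, starting from its rightmost point. The circles then converge to the lines of Theorem \ref{T2}.

\subsection{Limit of the functions $E_r$}

\begin{lemma}\label{L51}
The ratio $E_r(z)/E_r(2)$ converges to the function $E_r(\zeta)$ of (\ref{dataInf}), locally uniformly in $\zeta$. For large $T$, its modulus on $\Gamma_r$ and that of its inverse on $\gamma_r$ are at most $Ce^{-c|\zeta|^2}$.
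\end{lemma}

\begin{proof}
Drop the index $r$ and write $\tau=2T\delta t$. Up to a constant, $\log E$ equals
\[
\tau\bigl(z-4\log z+\log(z-1)\bigr)-4T^{2/3}\delta x\,\log\frac{z-1}{z^2}-\bigl(2T^{1/3}\delta h+O(1)\bigr)\log z .
\]
At $z=2$, the first non-constant Taylor terms of the three functions are $(z-2)^3/6$, $-(z-2)^2/4$ and $(z-2)/2$. This gives the limit.

On the circle $z=Re^{\I\phi}$ with $R=2+\eps d$,
\[
\frac1R\frac{\partial\log|E|}{\partial\cos\phi}=\tau-\frac n{|1-z|^2}
\ge\tau-\frac n{(1+\eps d)^2}=4T^{2/3}(d\,\delta t+\delta x)+O(T^{1/3}).
\]
On the circle $z=1+Re^{\I\phi}$ with $R=1-\eps d$,
\[
-\frac1R\frac{\partial\log|E|}{\partial\cos\phi}=\frac{\ell+n}{|z|^2}-\tau
\ge\frac{\ell+n}{(2-\eps d)^2}-\tau=2T^{2/3}(d\,\delta t-\delta x)+O(T^{1/3}).
\]
Since $d\,\delta t>|\delta x|$, both are at least $cT^{2/3}$. Integration from $\phi=0$ gives the bounds.
\end{proof}

\subsection{Limit of the probability}

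In the variables $(x;h)$, a lattice cell has the volume $v_T=(\eps^2/4)^m(\eps/2)^{m+1}$.

\begin{proposition}\label{P52}
The expression (\ref{main}) converges absolutely and is real-analytic. Moreover $\mathbf P/v_T-p(x;h)\to0$, locally uniformly.
\end{proposition}

\begin{proof}
\emph{Step 1: Normalization.} By (\ref{balance}), we may replace $E_r$ by $E_r/E_r(2)$. Write $\vp_r=c_r\widetilde\vp_r$, where
\[
c_0=2,\qquad c_m=4,\qquad c_r=\frac{2\eps\omega_r}{w_r-1},\quad
\widetilde\vp_r=\frac z2\Bigl(1-\frac\zeta{\omega_r}\Bigr)\quad(0<r<m).
\]
Put $\widetilde\theta_r=\theta_rc_{r-1}/c_r$. The kernel keeps its form in terms of $\widetilde\vp$ and $\widetilde\theta$, except that $\rho_r$ is divided by $c_r$. Since $D_N$ is holomorphic in $\theta_r\ne0$, we may integrate over $|\widetilde\theta_r|=1$.

\smallskip
\emph{Step 2: The perturbations of rank two.} For a perturbation $\mu\,u_1\otimes v_1+\xi\,u_2\otimes v_2$ of a kernel, the coefficient of $\mu\xi$ in the Fredholm determinant is bilinear and alternating in $(u_1,u_2)$, and also in $(v_1,v_2)$. It equals the coefficient of $\mu^2$ after setting $\xi=\mu$. Now
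\[
\frac1{1-z}=-1+\frac{\eps\zeta}{1+\eps\zeta},\qquad 1-z'=-1-\eps\zeta',\qquad dz=\eps\,d\zeta .
\]
So the coefficient of $\mu_r\xi_r$ is $-\eps^4c_r^{-2}$ times the coefficient of $\mu_r^2$ for the kernel in the variable $\zeta$ with
\[
\widetilde\rho_r=\mu_r\Bigl(\frac\zeta{1+\eps\zeta}+\zeta'\Bigr).
\]
Call the resulting determinant $\widetilde D_N$. Together with $d\theta_r=(c_r/c_{r-1})\,d\widetilde\theta_r$ and the sign in (\ref{finite}), each $r$ gives the factor $\eps^4/(c_{r-1}c_r)$. Also
\[
\frac{dw_r}{(w_r-1)^2c_r^2}=\frac{d\omega_r}{4\eps\,\omega_r^2},\qquad
\frac{\eps^{4m}}{c_0c_m(4\eps)^{m-1}}=2^mv_T .
\]
Hence $\mathbf P/v_T$ is exactly the right side of (\ref{main}), with $\widetilde D_N$ in place of $D_\infty$ and the $\omega_r$ on rescaled circles.

\smallskip
\emph{Step 3: Domination.} The kernel of $\widetilde D_N$ converges pointwise to that of $D_\infty$. On the contours we have $|\omega_r|\ge1$ and $|\omega_r-\zeta|\ge1$, and $|\zeta-\zeta'|\ge1$ wherever $S\neq0$. Also $|1+\eps\zeta|\ge\frac12$. Finally $1/|z|\le1+|\zeta|$, because $|z|\ge\eps$, and $|z|<1$ forces $|\zeta|>1/\eps$. Therefore
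\begin{equation}\label{poly}
|S(\zeta',\zeta)|\le C(1+|\zeta|)^C(1+|\zeta'|)^C,
\end{equation}
uniformly in $T$, in the $\omega_r$, and in $|\widetilde\theta_r|=|\mu_r|=1$. The same bound holds for the limiting kernel.

By Hadamard's inequality and Lemma \ref{L51}, the $n$-th integrand in (\ref{D}) is at most $C^nn^{n/2}\prod_ie^{-c|\zeta_i|^2}$. The weights $|\omega_r|^{-2}$ have an integrable majorant in the arc length. The coefficients in the $\mu_r$ are Cauchy integrals over $|\mu_r|=1$. Dominated convergence gives the limit, and shows that (\ref{main}) converges absolutely.

The Gaussian bounds on the lines persist for complex $(x;h)$ near a real point, so $p$ is real-analytic. It does not depend on $\Delta$, because $\mathbf P$ does not.
\end{proof}

\subsection{Identification of the limit}

Give the point $(\tau,k)$ the space coordinate $(\tau-k)/(4T^{2/3})$ and the time coordinate $k/N$. In these coordinates let $\LL_T$ be the function
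\[
\frac{L(\tau,k;\tau',k')-2(\tau'-\tau)-(k'-k)}{2T^{1/3}} .
\]
We use the following known facts. The first two are \cite[Theorems 1.7 and 1.8]{DV}, for Poisson lines in the direction $\rho=1$. They hold almost surely in a suitable coupling.
\begin{itemize}
\item[(a)] $\LL_T\to\LL$ in the hypograph topology. In particular, $\limsup\LL_T(u_T)\le\LL(u)$ whenever $u_T\to u=(x,s;y,t)$ with $s<t$.
\item[(b)] Any optimal paths from $(0,1)$ to $(N,N)$ converge, in these coordinates, to the graph of $\Pi$ in the Hausdorff topology.
\item[(c)] The law of $(L(0,1;N,N)-3N)/(2T^{1/3})$ converges to $F_2$; see \cite{J01}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $(x^T;h^T)$ correspond to $(K_r;A_r)$ under (\ref{scaling}). The point $(\tau_r,K_r)$ has the coordinates $(x_r^T,\,t_r-2\eps x^T_r)$. By (b), $x_r^T\to\Pi(t_r)$. Then (a) gives
\begin{equation}\label{limsup}
\limsup\,(h^T_{r+1}-h^T_r)\le\HH(t_{r+1})-\HH(t_r),\qquad0\le r\le m,
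\end{equation}
with $\HH(0)=0$. Adding these, $\limsup h^T_{m+1}\le\HH(1)$.

So the negative part of $\arctan\HH(1)-\arctan h^T_{m+1}$ tends to zero. By (c), so does the expectation of this bounded variable. Hence $h^T_{m+1}\to\HH(1)$ in probability. With (\ref{limsup}), this forces every increment to converge in probability. Thus $(x^T;h^T)$ converges in law to the vector of the theorem.

For continuous $F$ of compact support, $\mathbb E\,F(x^T;h^T)$ is a Riemann sum. By Proposition \ref{P52} it tends to $\int Fp$. So $p$ is the density.
\end{proof}

\section{The directed geodesic and Brownian bridges}

We first identify the lowest term of the series in (\ref{main}).

\begin{lemma}\label{L61}
Only the terms of $D_\infty$ with at least one variable on every $\Gamma_r$ contribute to $p$. The terms with exactly one variable on every $\Gamma_r$ contribute
\begin{equation}\label{p1}
p_1=2^m\int\ \prod_{r=1}^m(u_{r-1}-v_r)(u_r-v_{r-1})\ \prod_{r=0}^m\frac{E_r(u_r)}{E_r(v_r)}\,\frac{du_r\,dv_r}{(2\pi\I)^2(u_r-v_r)},
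\end{equation}
where $u_r$ and $v_r$ run upwards along $\Delta+\I\BR$ and $-\Delta+\I\BR$.
\end{lemma}

\begin{proof}
Suppose there is no variable on $\Gamma_r$, and hence none on $\gamma_r$. If $r<m$, the table (\ref{table}) shows that the term is a polynomial in $\theta_{r+1}$. If $r=m$, the coefficient of $\mu_m^2$ contains only powers $\theta_m^{-j}$ with $j\ge2$. In both cases a $\theta$-integral vanishes.

Now let $u_r$ and $v_r$ be the only variables on $\Gamma_r$ and $\gamma_r$, and orient all lines upwards. The two end blocks are $1/(u_0-v_0)$ and $1/(u_m-v_m)$. The $r$-th block has the rows $v_{r-1},u_r$ and the columns $u_{r-1},v_r$. The coefficient of $\mu_r^2$ in its determinant is
\[
\frac{(u_{r-1}+v_{r-1})(u_r+v_r)-(u_{r-1}+u_r)(v_{r-1}+v_r)}{\theta_r\,\vp_{r-1}(v_{r-1})\,\vp_r(u_r)}
=\frac{(u_{r-1}-v_r)(u_r-v_{r-1})}{\theta_r\,\vp_{r-1}(v_{r-1})\,\vp_r(u_r)} .
\]
The diagonals of the blocks form $m+1$ transpositions, so the product of the blocks carries the sign $(-1)^{m+1}$. The $m-1$ integrals
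\[
\int\frac{d\omega_r}{2\pi\I\,(\omega_r-u_r)(\omega_r-v_r)}=-\frac1{u_r-v_r}
\]
cancel this sign. Moving the lines to $\Re\zeta=\pm\Delta$ gives (\ref{p1}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Put $y_0=y_{m+1}=b_0=b_{m+1}=0$ and take $\Delta=\sqrt H$. On $\Gamma_r\cup\gamma_r$, for large $H$,
\[
|W(\zeta)|\le\exp\bigl(-\tfrac23\delta t_rH^{3/2}+CH^{3/4}-|\Im\zeta|^2\bigr).
\]
The constant in (\ref{poly}) for the limiting kernel does not depend on $\Delta$. By Lemma \ref{L61}, a contributing term has a variable on every $\Gamma_r$ and every $\gamma_r$. Since $\sum_r\delta t_r=1$, the terms with $n$ variables contribute at most
\[
\frac{n^{n/2}}{n!}\exp\Bigl(-\tfrac43H^{3/2}-c\,(n-2m-2)H^{3/2}+CnH^{3/4}\Bigr).
\]
Summing over $n>2m+2$ gives $p-p_1=O(e^{-(4/3+c')H^{3/2}})$ for some $c'>0$.

In (\ref{p1}) put $u_r=\sqrt H+H^{-1/4}U_r$ and $v_r=-\sqrt H+H^{-1/4}V_r$. Since $\sum_r\delta b_r=0$,
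\[
e^{\frac43H^{3/2}}\prod_r\frac{E_r(u_r)}{E_r(v_r)}\longrightarrow
\prod_r\exp\Bigl(\delta t_r(U_r^2+V_r^2)+(\delta y_r-\delta b_r)U_r+(\delta y_r+\delta b_r)V_r\Bigr),
\]
with a Gaussian majorant on the imaginary axes. Each difference $u_i-v_j$ is asymptotic to $2\sqrt H$. The Gaussian integrals give
\[
p_1\sim\frac{2^{m-2}}H\,e^{-\frac43H^{3/2}}\prod_{r=0}^m\frac1{2\pi\,\delta t_r}\exp\Bigl(-\frac{\delta y_r^2+\delta b_r^2}{2\,\delta t_r}\Bigr)
=2^m\,\frac{e^{-\frac43H^{3/2}}}{8\pi H}\,B(y)B(b).
\]
The theorem follows from the tail $F_2'(H)\sim e^{-\frac43H^{3/2}}/(8\pi H)$ of the Tracy--Widom density \cite{TW}.
\end{proof}

\section{Appendix: Summing over one group of particles}

\begin{proof}[Proof of Lemma \ref{L31}]
We prove the first identity by induction on $n$. Put $c_{ij}=1/(1-z_i/z_j')$ and $Q=\prod_iz_i/z_i'$. Then
\[
\frac{s_i}{s_j'}\,c_{ij}=c_{ij}-\frac1{q_i},\qquad c_{ij}-1=\frac{z_i}{z_j'}\,c_{ij}.
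\]
Fix $\beta_n=b$ and expand both determinants along their last columns. By the induction hypothesis and the first relation, the sum over $\beta_1\le\dots\le\beta_{n-1}\le b$ is
\[
Q^{-b}\prod_i(s_i'/s_i)^n\cdot[\xi]\det\Bigl[c_{ij}-\frac1{q_i}+\xi\Bigr].
\]
By (\ref{rankone}) the term $1/q_i$ may be dropped. The determinant is affine in $\xi$, so the second relation gives
\[
[\xi]\det[c_{ij}+\xi]=\det[c_{ij}]-\det[c_{ij}-1]=(1-Q)\det[c_{ij}].
\]
Finally $\sum_{b\le a}(1-Q)Q^{-b}=Q^{-a}$. This proves the first identity. The second follows from it on replacing $\beta_j$ by $-\beta_{n+1-j}$ and interchanging $z$ and $z'$.
\end{proof}

\end{document}
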